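# Waring's problem and Diophantine inequalities for generic real exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every real $\theta>1$, every large number lies within any prescribed distance of a sum of $2\lceil\theta\rceil$ $\theta$-th powers of primes, and every large integer is a sum of $2\lceil\theta\rceil$ numbers $\lfloor p^\theta\rfloor$. With only $\lceil\theta\rceil$ summands, the least possible, the expected asymptotic formula holds for almost all targets. Earlier bounds had order $\theta\log\theta$ for solubility and $\theta^2$ for counting. We also show that the exponents for which the inequality needs more than $C\theta$ summands form a set of Hausdorff dimension at most $33e^{-C/7}$.

## 1. Introduction

Let $\theta>1$ be non-integral. In the 1930s Segal introduced the problems

$$|x_1^\theta+\dots+x_s^\theta-\nu|<\tau, \tag{1}$$

$$\lfloor x_1^\theta\rfloor+\dots+\lfloor x_s^\theta\rfloor=n. \tag{2}$$

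Let $G(\theta)$ be the least $s$ such that, for every $\tau>0$, (1) is soluble in positive integers for all large real $\nu$. Let $G^*(\theta)$ be the least $s$ such that (2) is soluble for all large integers $n$. Define $H(\theta)$ and $H^*(\theta)$ in the same way with prime variables. There are only $O(N^{s/\theta})$ sums up to $N$, so all four numbers are at least $\lceil\theta\rceil$. The basic question is how close this bound is to the truth.

### Previous results

For solubility, Piatetski-Shapiro [PS] proved $H(\theta)\le(4+o(1))\theta\log\theta$, and Deshouillers [De] proved $G^*(\theta)\le(4+o(1))\theta\log\theta$. To my knowledge, the order $\theta\log\theta$ has not been improved for irrational exponents, even for almost all of them.

For the asymptotic formula, Arkhipov and Zhitkov [AZ] needed $O(\theta^2\log\theta)$ variables. Poulias [Po] treated general diagonal inequalities with $(\lfloor2\theta\rfloor+1)(\lfloor2\theta\rfloor+2)+1$ variables. Bhargava [Bh] recently reached $\theta^2+9\theta^{3/2}+1$ for (1) and (2) when $\theta>3$.

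For integer exponents $k$, Chow and Dietmann [CD] have just proved that $O(k)$ summands suffice in Waring's problem. Davidson and Wooley [DW] obtain $(6.1918+o(1))k$. These arguments use smooth numbers and congruences for $k$-th powers, and do not apply to irrational exponents or to primes. Brüdern and Dietmann [BD] handle diagonal inequalities in $s>2k$ variables by averaging over all $s$ coefficients. Here the coefficients are fixed and only the exponent varies.

### New results

**Theorem 1.** *For Lebesgue almost every $\theta>1$ the following hold.*

*(a) Each of $G(\theta),G^*(\theta),H(\theta),H^*(\theta)$ lies between $\lceil\theta\rceil$ and $2\lceil\theta\rceil$.*

*(b) Let $s=\lceil\theta\rceil$ and $\tau>0$. Then (1) is soluble in primes for a set of real $\nu$ of density one, and (2) is soluble in primes for a set of integers $n$ of density one.*

Part (b) is best possible, since fewer summands give density zero. The upper bound in (a) is within one of $\lfloor2\theta\rfloor+1$, which is what the circle method would give with full square-root cancellation.

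A linear bound also holds outside much smaller sets.

**Theorem 2.** *For every $C>0$,*
$$\dim_{\mathrm H}\{\theta>1: H(\theta)>C\theta\}\le 33e^{-C/7}.$$

Theorem 1 comes from a counting theorem. Fix $s\ge2$ and non-zero reals $\lambda_1,\dots,\lambda_s$. Let $w$ be either the constant $1$, or the function equal to $\log p$ at primes $p$ and $0$ elsewhere. For a vector $x$ put $w(x)=\prod w(x_i)$ and $S(x)=\sum\lambda_ix_i^\theta$. Define

$$\mathcal N(P;L,\tau)=\sum_{\substack{1\le x_i\le P\\ |S(x)-L|<\tau}}w(x),\qquad R(P;n)=\sum_{\substack{1\le x_i\le P\\ \sum\lfloor x_i^\theta\rfloor=n}}w(x).$$

Let $\varrho$ be the probability density of $S(u)$ for $u$ uniform in $(0,1]^s$, and put
$$V(L)=P^{s-\theta}\varrho(LP^{-\theta}).$$
Since $\hat\varrho(\xi)\ll(1+|\xi|)^{-s/\theta}$, the compactly supported function $\varrho$ is continuous when $s>\theta$.

**Theorem 3.** *For almost every $\theta>1$ and every $\eta>0$, the following hold as $P\to\infty$.*

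*(a) If $s>\theta$, then uniformly for $P^{\theta-s+\eta}\le\tau\le P$,*
$$\int_{\mathbb R}\Big|\frac{\mathcal N(P;L,\tau)}{2\tau}-V(L)\Big|\,dL=o(P^s).$$

*(b) If $s\ge2\lceil\theta\rceil$, then uniformly for all $L\in\mathbb R$ and $P^{\theta-\lfloor s/2\rfloor+\eta}\le\tau\le P$,*
$$\mathcal N(P;L,\tau)\ge2\tau V(L)-o(\tau P^{s-\theta}).$$

*(c) Let all $\lambda_i=1$. If $s>\theta$, then $\sum_n|R(P;n)-V(n)|=o(P^s)$. If $s\ge2\lceil\theta\rceil$, then $R(P;n)\ge V(n)-o(P^{s-\theta})$ uniformly in $n$.*

Part (a) says that the sums are equidistributed down to their mean spacing $P^{\theta-s}$, up to a factor $P^\eta$. For indefinite forms, $\varrho(0)$ is the positive constant $\Omega$ of [Po]. For positive forms, Dirichlet's integral gives

$$\varrho(y)=(\lambda_1\cdots\lambda_s)^{-1/\theta}\frac{\Gamma(1+1/\theta)^s}{\Gamma(s/\theta)}\,y^{s/\theta-1}\qquad(0<y\le\min_i\lambda_i). \tag{3}$$

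So (b) gives the lower bound in each of the asymptotic formulae of [Po, Theorems 1.1–1.3], with the correct constant, using $2\lceil\theta\rceil$ variables.

Theorem 1 follows on taking $\lambda_i=1$ and the prime weight. For its part (a), take $P^\theta$ equal to the target and use $\varrho(1)>0$. For its part (b), use $\varrho>0$ on $(0,1]$.

Two things are not proved here: a linear bound for *every* non-integral $\theta$, and an upper bound matching Theorem 3(b) for *every* $L$. The null set in Theorem 3 may depend on the $\lambda_i$.

### Method

We use no Weyl sum estimates. Each tuple $x$ defines a plane curve $\theta\mapsto\sum\lambda_i(x_i/P)^\theta$. Zahl's Kakeya inequality for curves [Za] shows that these $P^s$ curves do not concentrate (§2). Curves through a given point have many different slopes, and this turns non-concentration into equidistribution (§§3–4). Theorem 2 has a separate proof (§6).

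The use of Kakeya estimates for curves to study one-parameter families of projections goes back to Käenmäki, Orponen and Venieri [KOV]. The gain in §3 is a simple form of local smoothing; compare [CGY].

### Conventions

Write $e(z)=e^{2\pi iz}$ and $\hat\psi(\xi)=\int\psi(y)e(-\xi y)\,dy$. For kernels $\psi,\phi,\beta,\chi$, a subscript denotes dilation: $\psi_r(y)=r^{-1}\psi(y/r)$. We fix
$$\beta=\tfrac12\mathbf 1_{(-1,1)},\qquad \chi(y)=\Big(\frac{\sin\pi y}{\pi y}\Big)^2.$$
Then $\hat\chi(\xi)=\max(0,1-|\xi|)$, and $\chi\ge1/3$ on $[-1/2,1/2]$.

Vectors carry the sup norm, $x^\theta=(x_1^\theta,\dots,x_s^\theta)$, and $\langle y\rangle$ is the unit point mass at $y$. Estimates containing $\varepsilon$ hold for every $\varepsilon>0$.

The only arithmetic input is Huxley's prime number theorem in short intervals [Hu], which gives

$$\sum_{X<x\le X+Y}w(x)\sim Y\qquad\text{uniformly for }X^{0.59}\le Y\le X. \tag{4}$$

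## 2. Non-concentration

Put $F(u,\theta)=\sum_i\lambda_iu_i^\theta$. Call a box $\mathcal B=\prod_i(a_i,b_i]$ *regular* if the intervals $[a_i,b_i]$ are pairwise disjoint subsets of $(0,\infty)$. Fix a regular box $\mathcal B$ and a compact interval $J\subset(0,\infty)$. Implied constants may depend on these and on the other fixed data.

**Lemma 4.** *Let $\Lambda_\theta(u)=(\partial_\theta^jF(u,\theta))_{0\le j<s}$. Then $|\Lambda_\theta(u)-\Lambda_\theta(v)|\asymp|u-v|$ for $u,v\in\mathcal B$ and $\theta\in J$.*

*Proof.* Use the coordinates $\ell_i=\log u_i$. The $i$-th column of the Jacobian matrix is
$$\lambda_ie^{\theta\ell_i}\big(\theta\ell_i^j+j\ell_i^{j-1}\big)_{0\le j<s},$$
which involves no coordinate other than $\ell_i$. Row operations show that the determinant is
$$\theta^s\prod_i\lambda_ie^{\theta\ell_i}\prod_{i<i'}(\ell_{i'}-\ell_i).$$
This has constant sign and is bounded away from zero.

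We have $\Lambda_\theta(u)-\Lambda_\theta(v)=M(\log u-\log v)$, where the $i$-th column of $M$ is the average of the $i$-th Jacobian column between $\log v_i$ and $\log u_i$. By multilinearity, $\det M$ is an average of Jacobian determinants. Hence $M$ and $M^{-1}$ are bounded. ∎

We use the following result.

**Theorem Z** (Zahl [Za, Theorem 1.10]). *Let $k\ge1$ and $\mathcal F\subset C^\infty(J)$. Suppose that $\sup_{f\in\mathcal F}\|f^{(j)}\|_\infty<\infty$ for each $j$, and that for some $c>0$,*
$$\inf_{t\in J}\sum_{j=0}^k|f^{(j)}(t)-g^{(j)}(t)|\ge c\|f-g\|_{C^k(J)}\qquad(f,g\in\mathcal F).$$
*Let $\varepsilon>0$, and let $\delta>0$ be small enough in terms of these data. Suppose $\mathcal G\subset\mathcal F$ has at most $\rho/\delta$ elements in each $C^k$-ball of radius $\rho\ge\delta$. Then*
$$\Big\|\sum_{f\in\mathcal G}\mathbf 1_{f^\delta}\Big\|_{L^{(k+1)/k}(\mathbb R^2)}\le\delta^{-\varepsilon}(\delta\,\#\mathcal G)^{k/(k+1)},$$
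*where $f^\delta$ is the $\delta$-neighbourhood of the graph of $f$.*

Fix $0<\eta<1$. For large $P$ put
$$K=P^{\eta/(20s)},\qquad q=\frac{4s}{4s-1},\qquad q'=4s,$$
and consider scales

$$P^{-s+\eta}\le r\le K^{-2}. \tag{5}$$

Cut each side of $\mathcal B$ into $\asymp K$ equal parts, so that the resulting boxes $Q$ have diameter at most $1/K$. Their centres $u_Q$ are $\gg1/K$ apart. Set
$$\sigma_{Q,\theta}=P^{-s}\sum_{x\in\mathbb Z^s\cap PQ}\langle F(x/P,\theta)\rangle .$$

**Lemma 5.** *For a fixed Schwartz function $\phi$, uniformly in $Q$ and in $r$ satisfying (5),*
$$\Big(\int_J\big\||\phi_r|*\sigma_{Q,\theta}\big\|_q^q\,d\theta\Big)^{1/q}\ll P^\varepsilon K^{-s+1/q'}.$$

*Proof.* Consider the family
$$\mathcal F=\{T(F(u,\cdot)-F(v,\cdot)):\ u,v\in\mathcal B,\ T>0,\ T|u-v|\le1\},$$
which does not depend on $P$. By the mean value theorem, the derivatives of each order are uniformly bounded on $\mathcal F$.

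A difference $g$ of two members is a linear combination of $4s$ exponentials $e^{\ell\theta}$ with bounded $\ell$. It therefore solves a monic linear differential equation of order $4s$ with bounded coefficients. By Gronwall's inequality, the vector $(g,g',\dots,g^{(4s-1)})$ has comparable norms at all points of $J$. So Theorem Z applies with $k=4s-1$.

Put $\delta=Kr$, so that $P^{-s}\le\delta\le1/K$. For $x\in PQ$ let
$$f_x=K\big(F(x/P,\cdot)-F(u_Q,\cdot)\big)\in\mathcal F.$$
By Lemma 4, $\|f_x-f_{x'}\|_{C^k}\gg K|x-x'|/P$.

Let $d=\lceil C\delta^{1/s}P/K\rceil$ with $C$ a large constant. By (5), $\delta^{1/s}P/K\ge1$, so $d^s\ll\delta(P/K)^s$. Restrict $x$ to one class modulo $d\mathbb Z^s$. The points $Kx/P$ are then $C\delta^{1/s}$-separated and lie in a set of diameter at most $1$. The number of $f_x$ in a ball of radius $\rho\ge\delta$ is thus at most
$$\max\big\{1,\ O(C^{-s}\min(\rho,1)^s/\delta)\big\}\le\min(\rho,1)/\delta .$$

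Apply Theorem Z to each of the $d^s$ classes and add. This gives
$$\Big\|\sum_{x\in PQ}\mathbf 1\big(|z-f_x(\theta)|<\delta\big)\Big\|_{L^q(J\times\mathbb R,\ d\theta\,dz)}\ll\delta^{1-\varepsilon}(P/K)^s.$$
Substitute $z=K(y-F(u_Q,\theta))$ and divide by $rP^s$. This proves the lemma with $\beta$ in place of $|\phi|$. Finally, $|\phi|$ is dominated by a summable combination of translates of $\beta$. ∎

## 3. Decay of high frequencies

The next lemma says that waves moving at different velocities are nearly orthogonal on average over time.

**Lemma 6.** *Let $A>0$ and $\psi\in L^1(\mathbb R)$, and let $(v_l,b_l)$ be finitely many pairs of reals. Suppose that for each $l$ and each $\xi$ with $\hat\psi(\xi)\ne0$, at most $D$ indices $l'$ satisfy*

$$|(b_l-\xi v_l)-(b_{l'}-\xi v_{l'})|\le1/A. \tag{6}$$

*Then for $1\le q\le2$ and $g_l\in L^q(\mathbb R)$,*
$$\frac1A\int_{|h|\le A/2}\Big\|\sum_le(hb_l)(\psi*g_l)(\cdot-hv_l)\Big\|_q^q\,dh\le3\|\psi\|_1^q\,D^{q-1}\sum_l\|g_l\|_q^q.$$

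*Proof.* It suffices to prove the bound without the factor $3$ for the average against the probability measure $\chi_A(h)\,dh$. For $q=1$ this is the triangle inequality.

For $q=2$, Plancherel's theorem and the properties of $\hat\chi$ bound the average by
$$\int|\hat\psi(\xi)|^2\sum_{l,l'\text{ satisfying }(6)}|\hat g_l(\xi)\hat g_{l'}(\xi)|\,d\xi\le\|\psi\|_1^2\,D\sum_l\|g_l\|_2^2.$$
Riesz–Thorin interpolation gives the remaining cases. ∎

For $m\in\mathbb Z^s$ define
$$\mu_\theta^m=P^{-s}\sum_{x\in\mathbb Z^s\cap P\mathcal B}w(x)\,e(m\cdot x^\theta)\,\langle F(x/P,\theta)\rangle .$$
The twists $m\ne0$ are needed only for equation (2).

**Proposition 7.** *Fix $m$ and a Schwartz function $\psi$ with $\hat\psi$ compactly supported. Let $r$ satisfy (5). Assume one of the following.*

*(I) $m=0$, $\hat\psi$ vanishes near $0$, and $J'=J$.*

*(II) All $\lambda_i=1$, $m\ne0$, $m_s=0$, and $J'=\{\theta\in J:r\le P^{-\theta}<2r\}$.*

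*Then*
$$\int_{J'}\|\psi_r*\mu_\theta^m\|_1\,d\theta\ll K^{-1/(10s)}.$$

*Proof.* Put $A=K^{1/2}r\le K^{-3/2}$, and let $J''$ be the $A$-neighbourhood of $J'$. We use Lemmas 4 and 5 on a fixed interval slightly larger than $J$. In case (II), $P^{-\theta}\asymp r$ on $J''$. By Fubini's theorem, the integral is at most

$$\int_{J''}\frac1A\int_{|h|\le A/2}\|\psi_r*\mu^m_{\theta+h}\|_1\,dh\,d\theta. \tag{7}$$

**Step 1: each small box moves rigidly.** For $\theta\in J''$ put
$$v_Q=\partial_\theta F(u_Q,\theta),\qquad b_Q=\sum_im_i(Pu_{Q,i})^\theta\log(Pu_{Q,i}).$$
Since $A/K+A^2\ll rK^{-1/2}$, Taylor's theorem gives, for $x\in PQ$ and $|h|\le A/2$,
$$F(x/P,\theta+h)=F(x/P,\theta)+hv_Q+O(rK^{-1/2}),$$
$$m\cdot x^{\theta+h}=m\cdot x^\theta+hb_Q+O(K^{-1/2}\log^2P).$$
The second formula is trivial in case (I), and uses $rP^\theta\asymp1$ in case (II).

Choose a Schwartz function $\phi$ with $\hat\phi=1$ on the support of $\hat\psi$, so that $\psi_r=\psi_r*\phi_r$. Let $g_Q$ be the convolution of $\phi_r$ with the part of $\mu_\theta^m$ coming from $x\in PQ$. Then $|g_Q|\ll P^\varepsilon|\phi_r|*\sigma_{Q,\theta}$.

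Let $\mathcal Q_j$ be the set of $Q$ with $j/K\le F(u_Q,\theta)<(j+1)/K$. Only $O(K)$ of these sets are non-empty, and we ignore the others. Put
$$W_j(y)=\sum_{Q\in\mathcal Q_j}e(hb_Q)(\psi_r*g_Q)(y-hv_Q).$$
Translating $\psi_r$ by $t$ changes it by $O(|t|/r)$ in $L^1$. Hence

$$\|\psi_r*\mu_{\theta+h}^m\|_1\le\sum_j\|W_j\|_1+O(P^\varepsilon K^{-1/2}). \tag{8}$$

**Step 2: few boxes move together.** We claim that Lemma 6 applies to each $\mathcal Q_j$ with the kernel $\psi_r$ and with
$$D\ll K^{s-3/2}.$$

In case (I) we have $|\xi|\gg1/r$, so (6) forces $|v_Q-v_{Q'}|\ll K^{-1/2}$. For fixed $Q$, the points $\Lambda_\theta(u_{Q'})$ then lie in a box with sides
$$O(K^{-1}),\ O(K^{-1/2}),\ O(1),\dots,O(1).$$
They are $\gg1/K$ apart by Lemma 4, which proves the claim.

In case (II), $\alpha=-\xi P^{-\theta}$ is bounded. We have $b_Q-\xi v_Q=P^\theta(\log P)\,\Phi(u_Q)$, where
$$\Phi(u)=\sum_im_iu_i^\theta+\frac1{\log P}\sum_i(m_i+\alpha)u_i^\theta\log u_i.$$
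So (6) forces $|\Phi(u_Q)-\Phi(u_{Q'})|\ll K^{-1/2}$.

Choose $i$ with $m_i\neq0$, and fix all coordinates except $u_i$ and $u_s$. The map $(u_i,u_s)\mapsto(F,\Phi)$ differs from the bi-Lipschitz map $(u_i^\theta+u_s^\theta,\ m_iu_i^\theta)$ by a map with Lipschitz constant $O(1/\log P)$. It is therefore uniformly bi-Lipschitz for large $P$. Each of the $O(K^{s-2})$ choices of the other coordinates of $u_{Q'}$ thus allows $O(K^{1/2})$ boxes $Q'$. This proves the claim.

**Step 3: summation.** The function $W_j$ is a weighted sum of translates of $\psi_r$ centred within $O(1/K)$ of $j/K$. Since $\psi$ decays rapidly and $r\le K^{-2}$, there are intervals $I_j$ of length $O(1/K)$ with
$$\sum_j\int_{\mathbb R\setminus I_j}|W_j|\ll P^\varepsilon K^{-1}.$$
As $\sum_j|I_j|\ll1$, Hölder's inequality gives
$$\sum_j\|W_j\|_1\ll\Big(\sum_j\|W_j\|_q^q\Big)^{1/q}+P^\varepsilon K^{-1}.$$

Insert this in (8) and (7). By Hölder's inequality in $(\theta,h)$, Lemma 6 and Lemma 5, the main term is
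$$\ll\Big(D^{q-1}\sum_Q\int_{J''}\|g_Q\|_q^q\,d\theta\Big)^{1/q}\ll P^\varepsilon K^{(s-3/2)/q'}K^{s/q}K^{-s+1/q'}=P^\varepsilon K^{-1/(8s)}.$$
Taking $\varepsilon$ small completes the proof. ∎

## 4. Equidistribution for almost every exponent

For a bounded box $U\subset(0,\infty)^s$ define
$$T_U[\psi,m](L)=\sum_{x\in\mathbb Z^s\cap U}w(x)\,e(m\cdot x^\theta)\,\psi(L-S(x)).$$
Let $V_U$ be the density of the image under $S$ of Lebesgue measure on $U$. When $U=(0,P]^s$ we omit the subscript; this agrees with the earlier definition of $V$.

**Proposition 8.** *For almost every $\theta\in(1,s)$, the following hold for every $\psi\in L^1(\mathbb R)$ as $P\to\infty$.*

*(i) For every $\eta>0$, uniformly for $P^{\theta-s+\eta}\le\tau\le P$,*
$$\Big\|T[\psi_\tau,0]-\Big(\int\psi\Big)V\Big\|_1=o(P^s).$$

*(ii) If all $\lambda_i=1$, then $\|T[\psi,m]\|_1=o(P^s)$ for each $m\ne0$ with $m_s=0$.*

*Proof.* The total weight is $O(P^s)$. By density in $L^1$, we may therefore assume that $\hat\psi$ is supported in $[-B,B]$ for some positive integer $B$.

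We first prove both statements for $U=P\mathcal B$, where $\mathcal B$ is a regular box with rational vertices and $P$ runs through powers of two. With $r=\tau P^{-\theta}$ we have

$$T_U[\psi_\tau,m](P^\theta y)=P^{s-\theta}(\psi_r*\mu^m_\theta)(y),\qquad V_U(P^\theta y)=P^{s-\theta}V_{\mathcal B}(y). \tag{9}$$

Fix a rational $\eta\in(0,1/2)$ and a compact interval $J\subset(1,s-2\eta)$ with rational endpoints. Fix once and for all a Schwartz function $\phi$ with $\hat\phi=1$ on $[-1,1]$ and $\hat\phi$ supported in $[-2,2]$.

**Statement (i) for a regular box.** Let $r_1$ and $r_0$ be the least and greatest powers of two satisfying (5). Apply Proposition 7(I) to the kernel $\phi-\phi_2$ and sum over dyadic scales. This gives
$$\int_J\|(\phi_{r_1}-\phi_{r_0})*\mu_\theta^0\|_1\,d\theta\ll K^{-1/(10s)}\log P.$$
The right side is summable over powers of two $P$. So the integrand tends to zero for almost every $\theta\in J$.

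Next cut $\mathcal B$ into boxes with sides $\asymp K^{-3}$. Since $PK^{-3}\ge P^{9/10}$, (4) shows that the weights $P^{-s}w(x)$ with $x/P$ in such a box add up to $1+o(1)$ times its volume. On each box, $F$ varies by $O(K^{-3})=o(r_0)$. Hence
$$\|\phi_{r_0}*\mu_\theta^0-\phi_{r_0}*V_{\mathcal B}\|_1\to0.$$
Also $\phi_{r_0}*V_{\mathcal B}\to V_{\mathcal B}$ in $L^1$. Thus, for almost every $\theta\in J$,

$$\|\phi_{r_1}*\mu_\theta^0-V_{\mathcal B}\|_1\to0. \tag{10}$$

If $P^{-s+2\eta}\le r\le P^{1-\theta}$ and $P$ is large, then $\psi_r=\psi_r*\phi_{r_1}$. Convolve (10) with $\psi_r$, and note that $\psi_r*V_{\mathcal B}\to(\int\psi)V_{\mathcal B}$ in $L^1$ as $r\to0$. By (9), this gives (i) with $2\eta$ in place of $\eta$.

**Statement (ii) for a regular box.** For $\theta\in J$, let $r(\theta)$ be the power of two with $r(\theta)\le P^{-\theta}<2r(\theta)$. It satisfies (5) and takes $O(\log P)$ values. Apply Proposition 7(II) to the kernel $\phi_{1/B}$, and sum over these values and over $P$. We find that
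$$\|\phi_{r(\theta)/B}*\mu_\theta^m\|_1\to0$$
for almost every $\theta\in J$. Since $\psi_{P^{-\theta}}=\psi_{P^{-\theta}}*\phi_{r(\theta)/B}$, this gives (ii).

The exceptional sets depend only on $(\mathcal B,\eta,J,B,m)$, so their union is null.

**The full cube.** Let $P$ be any large real, and let $P_0\in[P,2P)$ be a power of two. Fix a large integer $M$ and cut $(0,1]^s$ into $M^s$ equal cubes $\mathcal B$. All but $O(M^{s-1})$ of them are regular. The sets $P_0\mathcal B\subset(0,P]^s$ with $\mathcal B$ regular cover $(0,P]^s$, apart from a set contained in $O(M^{s-1})$ dilated cubes. That set has volume and total weight $O(P^s/M)$ for large $P$. Sum the estimates over the regular cubes, let $P\to\infty$, and then let $M\to\infty$. ∎

## 5. Proof of Theorem 3

**Part (a).** Take $\psi=\beta$ in Proposition 8(i).

**Part (b).** We may assume that $\theta$ is not an integer. Split the variables into groups of sizes $s_1=\lfloor s/2\rfloor$ and $s_2=s-s_1$. Both sizes exceed $\theta$, so part (a) holds for both groups for almost every $\theta$. Use subscripts $1$ and $2$ for the two groups. Then $\varrho=\varrho_1*\varrho_2$, and both $\varrho_i$ are bounded.

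Fix $0<\gamma<1$, and put $\tau_1=(1-\gamma)\tau$ and $\tau_2=\gamma\tau$. By (a), the non-negative functions
$$g_i(y)=\frac{P^{\theta-s_i}}{2\tau_i}\,\mathcal N_i(P;P^\theta y,\tau_i)$$
tend to $\varrho_i$ in $L^1$, uniformly in $\tau$. We have
$$\int\mathcal N_1(P;L',\tau_1)\,\mathcal N_2(P;L-L',\tau_2)\,dL'\le2\tau_2\,\mathcal N(P;L,\tau).$$
Indeed, a tuple $x$ contributes at most $2\tau_2w(x)$ to the left side, and contributes only if $|S(x)-L|<\tau$. It follows that
$$\mathcal N(P;L,\tau)\ge2(1-\gamma)\tau P^{s-\theta}(g_1*g_2)(LP^{-\theta}).$$

Replacing each $g_i$ by $\min(g_i,\varrho_i)$ can only decrease the convolution. So at every point,

$$g_1*g_2\ge\varrho_1*\varrho_2-\|\varrho_2\|_\infty\|g_1-\varrho_1\|_1-\|\varrho_1\|_\infty\|g_2-\varrho_2\|_1. \tag{11}$$

Let $P\to\infty$ and then $\gamma\to0$.

**Part (c).** Let $s>\theta$. Say that a compactly supported function $\Xi$ on $\mathbb R\times(\mathbb R/\mathbb Z)^{s-1}$ is *good* if
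$$\sum_{n\in\mathbb Z}\Big|\sum_{1\le x_i\le P}w(x)\,\Xi\big(n-S(x);x_1^\theta,\dots,x_{s-1}^\theta\big)-V(n)\int\Xi\Big|=o(P^s).$$

First let $\Xi(z;t)=\psi(z)e(m\cdot t)$ with $\psi\in C_c^\infty$, and set $m_s=0$. The inner sum is $T(n)$, where $T=T[\psi,m]$. We have $T'=T[\psi',m]$ and $\int\psi'=0$. Proposition 8, with $\tau=1$, therefore gives
$$\sum_n\Big|T(n)-\int_n^{n+1}T\Big|\le\|T'\|_1=o(P^s).$$
Since $\varrho$ is continuous with compact support, also $\sum_n|V(n)-\int_n^{n+1}V|=o(P^s)$. Applying Proposition 8 to $T$ itself now shows that $\Xi$ is good.

Finite linear combinations of good functions are good. Any real, compactly supported, Riemann integrable function lies between two combinations of the functions above whose integrals are arbitrarily close. Since $w\ge0$, every such function is good.

Take $\Xi$ to be the indicator function of the set
$$0\le-z-\{t_1\}-\dots-\{t_{s-1}\}<1.$$
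Its integral is $1$, and the inner sum is exactly $R(P;n)$. This proves the first assertion.

For the second, split the variables as in (b). Then $R=R_1*R_2$ on $\mathbb Z$. The discrete version of (11) gives
$$R(P;n)\ge\sum_{n'}V_1(n')V_2(n-n')-o(P^{s-\theta}).$$
By uniform continuity of the $\varrho_i$, this Riemann sum is $V(n)+o(P^{s-\theta})$ uniformly in $n$. ∎

## 6. Proof of Theorem 2

Put $\gamma=e^{-(C-3)/7}$ and $a=\log(1/\gamma)$. Since $21\gamma\le33e^{-C/7}$, it suffices to bound the dimension by $21\gamma$. We may assume $\gamma<1/21$. Note that
$$2\lceil a\theta\rceil+\lceil5a\theta\rceil\le(7a+3)\theta=C\theta.$$

Fix $\tau\in(0,1]$ and a compact interval $J\subset(1,\infty)$ on which $k=\lceil a\theta\rceil$ and $j=\lceil5a\theta\rceil$ are constant. Let $E$ be the set of $\theta\in J$ for which (1), with $s=2k+j$, has no solution in primes for arbitrarily large $\nu$. By countable stability of Hausdorff dimension, it suffices to prove $\dim_{\mathrm H}E\le21\gamma$.

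Call $\theta$ *$N$-bad* if every closed interval of length $N^\gamma$ in $[0,N]$ contains a point at distance at least $\tau$ from all sums of $2k$ $\theta$-th powers of primes.

**Lemma 9.** *Let $N$ be large, and let $I\subset J$ be a closed interval of length at most $N^{-2/3}$. The $N$-bad points of $I$ can be covered by at most $N^{6\gamma}$ intervals of length $1/N$.*

*Proof.* We combine the classical method of diminishing ranges with the Fourier approach to exceptional projections, as in [Fa].

**A large separated set in the plane.** Let $\theta_0=\min I$ and $\mathcal L=\log N$. Define $X_1,\dots,X_k$ by
$$X_1^{\theta_0}=N\mathcal L^{-2},\qquad X_{i+1}^{\theta_0}=X_i^{\theta_0-1}\mathcal L^{-3}.$$
Let $\mathcal X$ be the set of tuples of primes $(p_i,p_i')_{i\le k}$ with $p_i\in(X_i,2X_i]$ and $p_i'\in(3X_i,4X_i]$. Then
$$\#\mathcal X=N^{2-2(1-1/\theta_0)^k+o(1)}\ge N^{2-2\gamma-o(1)}.$$

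To each tuple attach the point $(z_1,z_2)=\sum p^{\theta_0}(1,\log p)$, summed over its $2k$ primes. The $i$-th pair contributes
$$X_i^{\theta_0}\begin{pmatrix}1&0\\ \log X_i&1\end{pmatrix}\Lambda_{\theta_0}(p_i/X_i,\ p_i'/X_i),$$
where $\Lambda$ is the map of Lemma 4 with $s=2$ and $\lambda_1=\lambda_2=1$.

Suppose two tuples first differ in the $i$-th pair. The contributions of that pair differ by $\gg X_i^{\theta_0-1}/\mathcal L$, while all later pairs contribute $O(X_i^{\theta_0-1}/\mathcal L^2)$. Hence the points are $1$-separated for large $N$.

Let $\mu$ be the uniform probability measure on these points. Majorising the indicator function of a unit square by a translate of $9\chi\otimes\chi$ gives

$$\int_\Sigma|\hat\mu|^2\ll1/\#\mathcal X\qquad\text{for every axis-parallel unit square }\Sigma. \tag{12}$$

**An average over projections.** For $0\le h\le1$, let $\mu_h$ be the image of $\mu$ under $z_1+hz_2$. It is supported in $[N\mathcal L^{-2},N/2]$, and $\hat\mu_h(\alpha)=\hat\mu(\alpha,h\alpha)$.

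Put $M=N^\gamma$ and $\Delta=\beta_{\tau/4}-\beta_M$. Since $|\hat\Delta(\alpha)|\ll\min(M|\alpha|,1,|\alpha|^{-1})$, we have
$$|\hat\Delta(\alpha)|^2/|\alpha|\ll M(1+|\alpha|)^{-3}.$$
By Plancherel's theorem, the substitution $\alpha'=h\alpha$, and (12),

$$\int_0^1\|\Delta*\mu_h\|_2^2\,dh\ll M\iint_{|\alpha'|\le|\alpha|}\frac{|\hat\mu(\alpha,\alpha')|^2}{(1+|\alpha|)^3}\,d\alpha\,d\alpha'\ll\frac M{\#\mathcal X}. \tag{13}$$

**The contribution of a bad exponent.** Suppose $\theta_0+h_0\in I$ is $N$-bad and $h_0\le h\le h_0+1/N$. For every tuple in $\mathcal X$, Taylor's theorem gives
$$\sum p^{\theta_0+h_0}=z_1+hz_2+O(N^{-1/3}+\mathcal L^{-1}).$$
So every interval of length $M$ in $[0,N]$ contains a point at distance at least $\tau/2$ from $\operatorname{supp}\mu_h$.

Let $Z$ be the set of points at distance at least $\tau/4$ from that support. For each $y$ in the support, $Z\cap(y-M,y+M)$ has measure at least $\tau/2$. Since $\beta_{\tau/4}*\mu_h$ vanishes on $Z$,
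$$\|\Delta*\mu_h\|_1\ge\int_Z\beta_M*\mu_h\ge\frac\tau{4M}.$$
The function $\Delta*\mu_h$ is supported in $[0,N]$, so $\|\Delta*\mu_h\|_2^2\gg M^{-2}N^{-1}$.

By (13), a $1/N$-separated set of $N$-bad points in $I$ therefore has
$$\ll M^3N^2/\#\mathcal X\le N^{5\gamma+o(1)}$$
elements. A maximal such set yields the required cover. ∎

**Lemma 10.** *Let $\theta\in J$ and let $\nu$ be large. If (1) has no solution in $2k+j$ primes, then $\theta$ is $N$-bad for every $N\in[\nu^\gamma,\nu/2]$.*

*Proof.* Suppose not. Then there is an interval $[Y,Y+N^\gamma]\subset[0,N]$, each point of which is at distance less than $\tau$ from a sum of $2k$ $\theta$-th powers of primes.

Put $b=1-2/(5\theta)$. For large $z$ there is a prime $p$ with
$$\tfrac12z^b\le z-p^\theta\le z^b.$$
This follows from (4), because the condition defines an interval of length $\asymp(z^{1/\theta})^{3/5}$ near $z^{1/\theta}$.

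Apply this $j$ times, starting from $z=\nu-Y\in[\nu/2,\nu]$. Since $b^j\le e^{-2a}=\gamma^2$, we obtain primes with
$$0\le\nu-Y-p_1^\theta-\dots-p_j^\theta\le\nu^{\gamma^2}\le N^\gamma.$$
Adding $2k$ further primes now solves (1), a contradiction. ∎

To finish, let $N_i=\exp((3/2)^i)$, so that $N_{i+1}^{-2/3}=1/N_i$. Choose the integer $l\ge1$ with $2\gamma<(2/3)^l\le3\gamma$. Let $E_i$ be the set of $\theta\in J$ that are $N_t$-bad for all $t$ with $i<t\le i+l$.

Let $\theta\in E$, and let $\nu$ be a large target with no solution. Choose $i$ maximal with $N_{i+l}\le\nu/2$. Then $N_{i+l}\ge\nu^{1/2}$, and so $N_i\ge\nu^\gamma$. By Lemma 10, $\theta\in E_i$. Hence $E\subset\limsup E_i$.

Cover $J$ by $O(N_i)$ intervals of length $1/N_i$, and apply Lemma 9 successively with $N=N_{i+1},\dots,N_{i+l}$. This covers $E_i$ by
$$\ll N_i\prod_{t=i+1}^{i+l}N_t^{6\gamma}\le N_{i+l}^{3\gamma+18\gamma}$$
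intervals of length $1/N_{i+l}$. For every $d>21\gamma$, the series $\sum_iN_{i+l}^{21\gamma-d}$ converges. Therefore $\dim_{\mathrm H}E\le21\gamma$. ∎
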